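# The $E_1$ dichotomy for Borel equivalence relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $E_1$ conjecture: every Borel equivalence relation either embeds $E_1$ or is Borel reducible to the orbit equivalence relation of a Polish group action. We deduce that $E_1$ is the minimum treeable Borel equivalence relation that is not essentially countable, and that every idealistic Borel equivalence relation is Borel bireducible with an orbit equivalence relation.

## 1. Introduction

Friedman and Motto Ros [FM] showed that every analytic equivalence relation is Borel bireducible with a bi-embeddability relation. Isomorphism relations, and orbit equivalence relations of Polish group actions in general, are much more special. The obstruction cited in [FM] is the relation $E_1$ of eventual equality on $(2^\omega)^\omega$. Kechris and Louveau [KL] proved that $E_1$ is not Borel reducible to any orbit equivalence relation.

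The *$E_1$ conjecture*, which goes back to [KL] and to Hjorth and Kechris [HK], says that among Borel equivalence relations this is the only obstruction. It was known for:

- hypersmooth relations [KL], and countable unions of smooth relations (de Rancourt–Miller [dRM]);
- relations induced by ideals on $\omega$, by abelian Borel subgroups of Polish groups, or by increasing unions of Polishable subgroups (Solecki [So2, So3]);
- relations below $E_1\times E_0^\omega$ (Kanovei [Ka]);
- treeable relations, under a topological hypothesis on the treeing (Clemens–Lecomte–Miller [CLM]).

We prove it in general.

**Theorem 1.** *Let $E$ be a Borel equivalence relation on a Polish space. Exactly one of the following holds.*

1. *$E_1$ embeds continuously into $E$.*
2. *$E$ is Borel reducible to the orbit equivalence relation of a free Borel action of a Polish group.*

"Reducible" cannot be improved to "bireducible" [CM, Proposition 1.7].

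The first corollary answers Hjorth's question [Hj, Question 13], which was left open in [CLM].

**Corollary 2.** *A treeable Borel equivalence relation is either essentially countable or embeds $E_1$.*

The second answers [CM, Question 1.1] for Borel relations. Its conclusion about classwise isomorphism fails for analytic relations [KLS].

**Corollary 3.** *Every idealistic Borel equivalence relation is classwise Borel isomorphic to, and hence Borel bireducible with, a Borel orbit equivalence relation.*

By [KL], the two alternatives of Theorem 1 are exclusive, and $E_1\le_B E$ implies (1). So we must derive (2) from $E_1\not\le_B E$.

Sections 3–5 use Baire category to put an invariant notion of "meager" on the generic $E$-class. The key step is Proposition 4.1. Section 6 applies this in the Gandy–Harrington topology and obtains a uniform structure on every class. Section 7 builds the action.

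The strategy of treating closed sets first and then climbing the Borel hierarchy comes from work on Polishable subgroups [So3, FS]. The passage from an invariant ideal to a uniformity follows the idea of Weil's theorem on groups with an invariant measure. A related representation theorem, for relations with suitably Borel families of Polish topologies on their classes, is due to Chen [Ch]. Standard facts are from [Ke] and [HKL].

## 2. Spans

*Generic* means outside a meager set. Each Polish space has a fixed countable basis that contains the whole space. We freely pass to dense $G_\delta$ subsets, which does not affect the notions below.

A map is *category-preserving* if preimages of meager sets are meager. A continuous map $f:P\to X$ of Polish spaces has this property iff images of nonempty open sets are somewhere dense. In that case the image of an open set differs from the interior of its closure by a meager set, so $f$ is open over a dense $G_\delta$ subset of $X$. Hence the Kuratowski–Ulam theorem holds for $f$: a set with the Baire property is meager in $P$ iff it is meager in the fiber $P_x$ for generic $x$ [MT, Theorem A.1].

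The fiber product of two such maps is always taken over a dense $G_\delta$ set over which both are open. Its projections are category-preserving. It is therefore well defined and associative, up to dense $G_\delta$ subsets.

**Lemma 2.1.** *Let $f:T\to Y$ be a Borel map of Polish spaces. There is a Borel set $Y'\subseteq Y$, with a finer Polish topology, such that a Borel set $B\subseteq Y$ is meager in $Y'$ iff $f^{-1}(B)$ is meager. If $Y=X\times L$ and the first coordinate of $f$ is continuous and category-preserving, then the same equivalence holds between $T_x$ and $Y'_x$ for generic $x$.*

*Proof.* The $\sigma$-ideal $I$ of Borel sets with meager preimage is ccc. So for each basic $W\subseteq T$ there is a Borel set $B_W$, least modulo $I$, whose preimage is comeager in $W$. Refine the topology of $Y$ to make each $B_W$ open, and delete the open sets that lie in $I$. In the resulting space $Y'$, nonempty open sets are $I$-positive, and every $I$-positive Borel set contains one of them modulo $I$. Thus $I$ is the meager ideal of $Y'$.

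For the second assertion, shrink $T$ so that $f:T\to Y'$ is continuous. Apply Kuratowski–Ulam to the images of the basic open sets. For generic $x$, the map $T_x\to Y'_x$ is then category-preserving with dense image. ∎

A *span* from $Y$ to $X$ is a Polish space $P$ with continuous category-preserving maps $s:P\to Y$ and $r:P\to X$. We use the following terms.

- A *portion* of $P$ is a nonempty open subset.
- The *support* $|P|$ is the closure of $(s,r)(P)$ in $Y\times X$. We write $P\le Q$ for $|P|\subseteq|Q|$, and $P\le K$ for $|P|\subseteq K$.
- The *source* $\operatorname{src}P$ and *target* $\operatorname{tgt}P$ are the interiors of the closures of $s(P)$ and $r(P)$. The span is *full* if $\operatorname{src}P=Y$.
- The inverse $P^{-1}$ exchanges $s$ and $r$. The product $PQ$ is the fiber product of $r_P$ and $s_Q$. It is nonempty iff $\operatorname{tgt}P$ meets $\operatorname{src}Q$.
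- A product of nonempty spans is *matched* if the target of each factor is the source of the next.

Every portion of a product contains a matched product of portions. We use three rules throughout.

**(S1)** Source, target and product are monotone for $\le$. Indeed, $|PQ|$ meets an open rectangle $A\times B$ iff $\operatorname{tgt}(P\cap s^{-1}A)$ meets $\operatorname{src}(Q\cap r^{-1}B)$.

**(S2)** If $\operatorname{src}h\subseteq\operatorname{tgt}P$, then $h\le P^{-1}Ph$, and symmetrically on the right. Indeed, $|P^{-1}P|$ contains the diagonal of $\operatorname{tgt}P$.

**(S3)** For generic $x$, the section $|P|^x=\{y:(y,x)\in|P|\}$ is the closure of $s(r^{-1}x)$. Indeed, for basic $A$ the set $r(s^{-1}A)$ differs from its closure by a meager set. Consequently, for generic $a$, if $(y,a)\in|P|$ and $(a,x)\in|Q|$, then $(y,x)\in|PQ|$.

A subset of $Y\times X$ is *negligible* if it is contained in $(M\times X)\cup(Y\times M')$ with $M,M'$ meager. The next lemma is a version of Solecki's covering theorem [So1].

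**Lemma 2.2.** *Let $A\subseteq Y\times X$ be analytic and let $\mathcal K$ be a family of closed sets. Either $A$ is covered by a negligible set and countably many members of $\mathcal K$, or there is a nonempty span with image in $A$, no portion of which is $\le$ a member of $\mathcal K$.*

*Proof.* Write $A$ as a continuous image of $\omega^\omega$, and delete all open sets whose images can be covered in this way. Suppose a nonempty closed set remains. No portion of it has an image that can be so covered. In particular both projections of each portion are nonmeager, so it is the required span. ∎

## 3. Towers

In Sections 3–5, $E$ is a Borel equivalence relation on a nonempty Polish space $X$, and **there is no continuous reduction of $E_1$ to $E$.**

An *$E$-span* is a span from $X$ to $X$ with image in $E$. Let $P$ be a span from $Y$ to $X$. An *extension* of $P$ is a portion of $Ph$ for some $E$-span $h$. A closed set $K\subseteq Y\times X$ *absorbs* $P$ if some extension of $P$ is $\le K$.

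An $E$-span $P$ can also be regarded as a span from the space $P$ to $X$, with $s$ the identity. This is what we mean when we say that a closed subset of $P\times X$ absorbs $P$. Non-absorbing closed sets are preserved by finite unions and by pullback to extensions.

A *tower* is a sequence $D_0,D_1,\dots$ of full $E$-spans. We may assume that all their maps $s,r$ are open and that each $s$ is onto. To arrange this, apply Kuratowski–Ulam countably many times. This gives a dense $G_\delta$ set $X_0$, over which the maps are open and each $s$ is onto, such that $s^{-1}X_0\cap r^{-1}X_0$ is comeager in every fiber over $X_0$. Then restrict everything to $X_0$.

Put $D^k=D_0\cdots D_{k-1}$. The space of *rays* is
$$\Xi=\Big\{\xi\in\prod_m D_m: r(\xi_m)=s(\xi_{m+1})\text{ for all }m\Big\}.$$
The maps $\xi\mapsto\xi|k\in D^k$ and $z(\xi)=s(\xi_0)$ are open. A subset of $\Xi\times X$ is *thin* if it is the pullback of a closed subset of some $D^k\times X$ that does not absorb $D^k$.

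**Lemma 3.1.** *If $O\subseteq\Xi$ is nonempty and open, then $\{(\xi,x):\xi\in O,\ z(\xi)\mathrel Ex\}$ is not covered by a negligible set and countably many thin sets.*

*Proof.* Suppose it is. By grouping consecutive levels and taking finite unions, we may assume that the thin sets increase and come from closed sets $K_n\subseteq D^{n+1}\times X$. There are then dense open sets $G_j\subseteq\Xi$ such that, for $\xi,\xi'\in O\cap\bigcap_jG_j$,
$$z(\xi)\mathrel Ez(\xi')\ \Longrightarrow\ (\xi|(n+1),z(\xi'))\in K_n\text{ for all large }n.\tag{1}$$

For basic $W\subseteq D^{n+1}$, consider the set of $(v,x)\in E$ with $\emptyset\ne W\cap r^{-1}(v)\subseteq K_n^x$. It is Borel, since $r$ is open. It is also negligible: otherwise Lemma 2.2 gives an $E$-span $h$ inside it, and $Wh$ witnesses that $K_n$ absorbs $D^{n+1}$. So there is a comeager $X_1\subseteq X$ such that
$$K_n^x\text{ is nowhere dense in }r^{-1}(v)\quad\text{whenever }v,x\in X_1\text{ and }v\mathrel Ex.\tag{2}$$

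We now build a reduction of $E_1$. At stage $j$, a *node of level $m$* is a function $t:[m,j)\times j\to2$. For $m\ge j$ there is just one node. The parent of a node is its restriction to level $m+1$. A *configuration* assigns a point of $D_m$ to each node of level $m$, so that $r$ at each node equals $s$ at its parent. Each node $t$ of level $0$ thus determines a ray $\xi^t$.

Configurations form a Polish space. Restriction to a nonempty set of nodes closed under parents is an open map, because the missing nodes can be attached one at a time along the open maps $r$.

Suppose nodes $t,t'$ of level $0$ have different ancestors at level $n$. Then the closed condition
$$(\xi^t|(n+1),z(\xi^{t'}))\in K_n\tag{3}$$
is nowhere dense. To see this, restrict to the ancestors of $t$ and $t'$. Fix generically all values except those at the ancestors of $t$ of level at most $n$. The remaining values range over a fiber of $D^{n+1}$, and (2) applies.

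Recursively choose open sets $W^j_{m,t}\subseteq D_m$, all but finitely many equal to $D_m$ at each stage, such that:

- some configuration takes its values in these sets;
- $\overline{W^{j+1}_{m,t}}$ is contained in the stage $j$ set of the restriction of $t$;
- $W^j_{m,t}$ has diameter at most $2^{-j}$, in a fixed complete metric, when $m<j$;
- every ray through the sets along a level $0$ node lies in $O\cap G_j$;
- (3) fails for all rays through the sets along $t$ and $t'$, whenever $t,t'$ have different ancestors at level $n$.

To pass from $j$ to $j+1$, copy a stage $j$ configuration along the restriction maps. Perturb it to a generic configuration, and take small neighborhoods.

For $\alpha\in(2^\omega)^\omega$, let $\xi^\alpha_m$ be the point of $\bigcap_jW^j_{m,\alpha|[m,j)\times j}$. Then $\xi^\alpha$ is a ray that depends continuously on $\alpha$. If $\alpha,\beta$ agree from column $m$ on, then $\xi^\alpha_m=\xi^\beta_m$, so $z(\xi^\alpha)\mathrel Ez(\xi^\beta)$. If they differ in infinitely many columns, then (1) shows that these two points are inequivalent. So $\alpha\mapsto z(\xi^\alpha)$ is a continuous reduction of $E_1$ to $E$, a contradiction. ∎

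The next lemma gives a single span that lies beyond all levels of the tower.

**Lemma 3.2.** *For each $m\ge1$ there are a full $E$-span $U$ and a continuous category-preserving map from $S=D^mU$ to $\Xi$, commuting with the projections to $D^m$, such that no thin set absorbs $S$, regarded as a span from $\Xi$ to $X$.*

*Proof.* Let $\Xi'$ be the ray space of $D_m,D_{m+1},\dots$, so that $\Xi=D^m\times_X\Xi'$. Apply Lemmas 3.1 and 2.2 over each basic open subset of $\Xi'$, and take the disjoint union. This gives a full span $U$ from $\Xi'$ to $X$, no portion of which is $\le$ a thin subset of $\Xi'\times X$. Composing $s$ with $z:\Xi'\to X$ makes $U$ an $E$-span. The map $S\to\Xi$ is $\mathrm{id}\times s$.

Suppose the pullback of a closed set $K\subseteq D^k\times X$ absorbs $S$. We may assume $k>m$. Then $WU'h\le K$ for a matched product, viewed from $D^k$, where $W$ and $U'$ are portions of $D^m$ and $U$.

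Put $D'=D_m\cdots D_{k-1}$ and view $U'$ as a span from $D'$ to $X$. By the choice of $U$, its support absorbs $D'$. So $W_1h_1\le U'$ for a matched product with $W_1$ a portion of $D'$. Multiply on the right by $h$, and on the left by $W\times_XD'$, regarded as a span from $D^k$ to $D'$. By (S1), $WW_1h_1h$ is nonempty and is $\le K$. Thus $K$ absorbs $D^k$. ∎

## 4. Large spans

Call an $E$-span *large* if, for each portion $W$, the support $|W|$ absorbs every nonempty $E$-span $q$ with $\operatorname{src}q\subseteq\operatorname{src}W$.

It suffices to find, for each portion $W$, a nonempty open $A\subseteq\operatorname{src}W$ such that this holds whenever $\operatorname{src}q\subseteq A$. Indeed, given $W$ and $q$, apply this to $W\cap s^{-1}(\operatorname{src}q)$ and then shrink $q$.

**Proposition 4.1.** *There is a full large $E$-span $R$ isomorphic to its inverse.*

*Proof.* Fix a continuous surjection $\pi=(\pi_1,\pi_2):\omega^\omega\to E$. For $\sigma\in\omega^{<\omega}$ put $E_\sigma=\{\pi(u):\sigma\subseteq u\}$.

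Let $P$ be a nonempty $E$-span. Call $\sigma$ *$P$-null* if $\{(p,x):(s(p),x)\in E_\sigma\}$ is covered by a negligible set and countably many closed subsets of $P\times X$ that do not absorb $P$. Call $\sigma$ *$P$-thick* if it is not $P'$-null for any extension $P'$ of $P$. Both properties pass to extensions. The empty sequence is always thick, by the Baire category theorem applied to the graph of $r$.

*Step 1: a tower.* Let $D_0$ be the identity span. Suppose $D^k$ is given. For each basic portion $P$ and each $\sigma$, choose $h$ such that $\sigma$ is null or thick for some portion of $Ph$. Let $D_k$ be the disjoint union of these spans $h$ and the identity span.

Let $N_\sigma$ be the set of rays $\xi$ such that some $\xi|k$ lies in a portion $P$ of $D^k$ for which $\sigma$ is thick. Define $N'_\sigma$ in the same way with "null". These sets are open and disjoint, and their union is dense by construction. Put $\Xi_0=\bigcap_\sigma(N_\sigma\cup N'_\sigma)$ and
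$$\Lambda=\{(\xi,u)\in\Xi_0\times\omega^\omega:\ \xi\in N_{u|n}\text{ for all }n\}.$$
This is closed in $\Xi_0\times\omega^\omega$. Put $s(\xi,u)=\xi$ and $r(\xi,u)=\pi_2(u)$.

If $\sigma$ is $P$-thick, then $s(P)$ lies in the closure of the first projection of $E_\sigma$. Hence $z(\xi)=\pi_1(u)$ on $\Lambda$, and so $z(\xi)\mathrel Er(\xi,u)$.

A basis of $\Lambda$ is given by the sets
$$\Lambda(P,\sigma)=\{(\xi,u)\in\Lambda:\xi|m\in P,\ \sigma\subseteq u\},$$
where $P$ is a portion of some $D^m$ and $\sigma$ is $P$-thick. Let $\Gamma(P,\sigma)$ be the closure of the image of $\Lambda(P,\sigma)$ in $\Xi\times X$. Let $S_P=PU$ be the portion over $P$ of the span from Lemma 3.2.

*Step 2: $\Gamma(P,\sigma)$ absorbs every extension $S'$ of $S_P$.* Suppose that $\xi\in\Xi_0$, $\xi|m\in P$, and $(z(\xi),x)=\pi(u)$ with $\sigma\subseteq u$. Then either $(\xi,u)\in\Lambda(P,\sigma)$, or $\xi\in N'_{u|n}$ for some $n$. By the definition of "null", the set
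$$\{(\xi,x):\xi|m\in P,\ (z(\xi),x)\in E_\sigma\}$$
is therefore covered by $\Gamma(P,\sigma)$, a negligible set, and countably many thin sets.

Pull this cover back to $S'\times X$. The thin sets do not absorb $S'$, by Lemma 3.2. But $S'$, regarded as an $E$-span, is an extension of $P$, so $\sigma$ is not $S'$-null. Hence $\Gamma(P,\sigma)$ absorbs $S'$.

In particular, both projections of $\Gamma(P,\sigma)$ are somewhere dense. So $\Lambda$ is a span from $\Xi$ to $X$. Taking $\sigma=\emptyset$ shows that it is full.

*Step 3: the $E$-span $R_0=\Lambda^{-1}\Lambda$ is large.* Each portion $W$ of $R_0$ contains some $\Lambda_1^{-1}\Lambda_2$, where $\Lambda_i=\Lambda(P,\sigma_i)$ with the same $P$. By Step 2, choose an extension $S_1$ of $S_P$ with $S_1\le\Lambda_1$.

Let $q$ be a nonempty $E$-span with $\operatorname{src}q\subseteq\operatorname{tgt}S_1$. Then $S_1q$ is again an extension of $S_P$. By Step 2 there is a matched product $S_1'q'h\le\Lambda_2$, where $S_1'$ and $q'$ are portions of $S_1$ and $q$. Hence
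$$q'h\le (S_1')^{-1}S_1'q'h\le\Lambda_1^{-1}\Lambda_2\le W.$$
So $A=\operatorname{tgt}S_1$ satisfies the criterion stated before the proposition.

*Step 4: fullness.* For any $E$-spans $P_1,P_2$, the product $P_1R_0P_2$ is large. To see this, take a matched product of portions $W_1WW_2$ and a nonempty $q$ with $\operatorname{src}q\subseteq\operatorname{src}W_1$. Since $|W|$ absorbs $W_1^{-1}q$, there is a matched product $(W_1')^{-1}q'h\le W$. Then $q'hW_2$ is nonempty and is $\le W_1WW_2$.

Now regard $\Lambda$ as a full $E$-span via $z$, and put $R=\Lambda R_0\Lambda^{-1}$. ∎

Call a closed set $K\subseteq X^2$ *small* if there is a full $E$-span $P$ such that no nonempty product $WW^{-1}h$ is $\le K$, where $W$ ranges over portions of $P$ and $h$ over $E$-spans.

**Proposition 4.2.** *There is an $E$-span $Q$ with target $X$ such that every portion $W$ of $Q$ has these properties.*

*(a) If $q$ is a nonempty $E$-span with $\operatorname{tgt}q\subseteq\operatorname{tgt}W$, then some portion of $Qq$ is $\le W$.*

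*(b) $W$ is not $\le$ any small set.*

*Proof.* First we find one $E$-span $H$ that witnesses all instances of the largeness of $R$:

> $(*)$ If $W$ is a portion of $R$ and $q$ is a nonempty $E$-span with $\operatorname{src}q\subseteq\operatorname{src}W$, then some portion of $qH$ is $\le W$.

Fix a basic $W$. Let $\mathcal K$ consist of the supports of those $E$-spans $q$ for which some matched product $qh$ is $\le W$. By largeness and Lemma 2.2, $E\cap(\operatorname{src}W\times X)$ is covered by a negligible set and countably many $|q_i|\in\mathcal K$, with witnesses $h_i$. Any $q$ as in $(*)$ has a portion $q'\le q_i$ for some $i$, and then $\emptyset\ne q'h_i\le W$. Let $H$ be the disjoint union of the identity span and all the $h_i$, over all basic $W$.

Put $Q=R^3HH^{-1}$.

(a) Let $W_2W_3$ be a matched product of portions of $R$, and let $p$ be a nonempty $E$-span with $\operatorname{tgt}p\subseteq\operatorname{tgt}W_3$. Since $R^{-1}$ is large, there is a matched product $gp'\le W_3$, with $p'$ a portion of $p$. By $(*)$ there is a matched product $g'h\le W_2^{-1}$ of portions of $g$ and $H$. Then
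$$\emptyset\ne h^{-1}p'\le h^{-1}(g')^{-1}g'p'\le W_2W_3.$$
So some portion of $H^{-1}p$ is $\le W_2W_3$.

Now take $W$ and $q$ as in (a). After shrinking both, $W$ is a matched product $W_1W_2W_3G$, where the $W_i$ are portions of $R$, and $\operatorname{tgt}q\subseteq\operatorname{tgt}G$. Apply the previous paragraph to $p=qG^{-1}$ and use (S2). This gives a portion $J_2$ of $H^{-1}q$ with $J_2\le W_2W_3G$. By $(*)$, some portion $J_1$ of $R^3H$ is $\le W_1\cap r^{-1}(\operatorname{src}J_2)$. Then $J_1J_2$ is a portion of $Qq$, and it is $\le W$.

(b) The portion $W$ contains a matched product $W_1W_2$ of portions of the large spans $R$ and $R^2HH^{-1}$. Let $P$ be any full $E$-span. There is a matched product $P_1h_1\le W_1$, with $P_1$ a portion of $P$. Since $|W_2|$ absorbs $h_1^{-1}P_1^{-1}$, there is a matched product $h_2^{-1}P_2^{-1}h\le W_2$, where $h_2$ and $P_2$ are portions of $h_1$ and $P_1$. Hence
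$$\emptyset\neq P_2P_2^{-1}h\le P_2h_2h_2^{-1}P_2^{-1}h\le W.\qquad∎$$

## 5. An invariant ideal on the generic class

Fix $Q$ as in Proposition 4.2.

**Lemma 5.1.** *There is a span $T$ from $X$ to $X$, with target $X$, that has the following properties. Let $I_x$ be the ideal of Borel sets $B\subseteq X$ such that $s^{-1}(B)$ is meager in $r^{-1}(x)$.*

*(i) For every $F_\sigma$ set $F\supseteq E$, generic $t\in T$ satisfies $(s(t),r(t))\in F$.*

*(ii) For every small set $K$, generic $t\in T$ satisfies $(s(t),r(t))\notin K$.*

*(iii) $I_x=I_{x'}$ for all $E$-related $x,x'$ in some comeager set.*

*(iv) For generic $x$ and every basic $W\subseteq Q$, the set $|W|^x$ is empty or $I_x$-positive.*

*Proof.* Let $\mathcal P_x$ be the family of nonempty sets $|W|^x$, for basic $W\subseteq Q$. Choose a dense $G_\delta$ set $X_0\subseteq r(Q)$ on which (S3) holds for all basic $W$, and on which the conditions $|W|^x\neq\emptyset$ and $|W|^x\subseteq|W'|^x$ are clopen. Fix a complete metric on $X$.

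Let $T$ consist of the pairs $t=(x,(W_k)_k)$, with $x\in X_0$ and each $W_k$ basic, such that
$$\emptyset\ne|W_{k+1}|^x\subseteq|W_k|^x,\qquad\operatorname{diam}s(W_k)\le2^{-k}.$$
It is a closed subset of $X_0\times\omega^\omega$. Put $r(t)=x$, and let $s(t)$ be the point of $\bigcap_k|W_k|^x$.

A basic portion of $T$ is given by an open set $B\subseteq X_0$ and a sequence $W_0,\dots,W_k$ that is admissible throughout $B$. Its support equals that of $W_k\cap r^{-1}B$. So $T$ is a span, and (ii) follows from Proposition 4.2(b).

If $E$ is covered by countably many closed sets, then some portion of $W_k\cap r^{-1}B$ is $\le$ one of them. We can take $W_{k+1}$ inside that portion. This proves (i). Property (iv) is immediate.

For (iii), fix a basic $W$. Consider the Borel set of pairs $(x',x)\in E\cap X_0^2$ for which $|W|^x$ is nonempty but contains no member of $\mathcal P_{x'}$. If this set were not negligible, it would contain the image of a nonempty span $q$. Proposition 4.2(a) would give a basic $W'$ and a portion $q'$ of $q$ with $\operatorname{src}q'\subseteq\operatorname{tgt}W'$ and $W'q'\le W$. At a generic point of $q'$, (S3) then gives $\emptyset\ne|W'|^{x'}\subseteq|W|^x$, a contradiction.

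So for $E$-related $x,x'$ in a comeager set, every member of either of $\mathcal P_x,\mathcal P_{x'}$ contains a member of the other. Consider the game in which two players alternately choose a decreasing sequence from $\mathcal P_x$. By the Banach–Mazur theorem, $B\in I_x$ iff the second player can make the sequence shrink to a point outside $B$. Strategies transfer between $\mathcal P_x$ and $\mathcal P_{x'}$, so $I_x=I_{x'}$. ∎

The span $T$ need not be an $E$-span. We correct this by adding generic parameters.

An *invariant cover* of $(X,E)$ is a Borel set $X'\subseteq X\times L$, where $L$ is Polish, together with a finer Polish topology on $X'$, such that:

- the projection $X'\to X$ is category-preserving and has dense image;
- for all $E$-related $x,x'$ in some comeager set, the same Borel subsets of $L$ are meager in the fibers $X'_x$ and $X'_{x'}$.

For $B\subseteq X^2$, let $B^*$ be its pullback to $(X')^2$. Let $\Delta$ be the closed relation on $X'$ of having the same parameter in $L$, and put $E'=E^*\cap\Delta$.

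The standing hypothesis holds for $(X',E')$. Indeed, along a continuous reduction of $E_1$ to $E'$ the parameter would be constant, since $E_1$-classes are dense. We would then have a continuous reduction of $E_1$ to $E$.

We need three ways of constructing invariant covers.

1. By Lemmas 2.1 and 5.1(iii), the map $(r,s):T\to X^2$ yields an invariant cover whose generic fibers carry the ideals $I_x$.
2. An invariant cover of $(X',E')$ is an invariant cover of $(X,E)$. This is Kuratowski–Ulam, applied inside the fibers over $X$.
3. The fiber product of countably many invariant covers is an invariant cover, both of $X$ and of each factor. Indeed, two fibers with the same meager Borel sets share a dense $G_\delta$ subspace, and this passes to countable products.

**Lemma 5.2.** *Let $X'$ be an invariant cover and $P$ a full $E$-span. There is a full $E'$-span $P^*$ with the following property. Let $K\subseteq X^2$ be closed, and suppose $\emptyset\ne WW^{-1}h\le K^*$, where $W$ is a portion of $P^*$ and $h$ is an $E'$-span. Then there are portions $W_0$ of $P$ and $h_0$ of $h$ such that*
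$$\operatorname{src}h_0\subseteq\operatorname{src}W,\qquad \operatorname{src}\bar h_0\subseteq\operatorname{src}W_0,\qquad W_0W_0^{-1}\bar h_0\le K.$$
*Here the bar denotes projection to an $E$-span. In particular, small sets pull back to small sets.*

*Proof.* Form the fiber products of $X'\to X$ with $s:P\to X$ and with $r:P\to X$. Both are subsets of $P\times L$. By invariance and Kuratowski–Ulam they have the same meager Borel sets, so they share a dense $G_\delta$ subspace $P^*$. The maps $(p,a)\mapsto(s(p),a)$ and $(p,a)\mapsto(r(p),a)$ make $P^*$ a full $E'$-span.

Keeping $W^{-1}h$ nonempty, shrink $W$ to the form $\{(p,a):p\in W_1,\ (r(p),a)\in B\}$, with $W_1$ and $B$ open. The first description of $P^*$ identifies the spaces $(P^*)^{-1}h$ and $P^{-1}\bar h$. So $W^{-1}h$ contains a matched product $W_0^{-1}\bar h_0$ with $W_0\subseteq W_1$.

Let $(p',p,\eta)$ be a generic point of $W_0W_0^{-1}\bar h_0$, and let $a$ be the parameter of $\eta$. Then $((p',a),(p,a),\eta)\in WW^{-1}h$. Hence $W_0W_0^{-1}\bar h_0\le K$. ∎

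Call $B\subseteq X^2$ *tame* if there are an invariant cover $X'$, an open set $O\subseteq(X')^2$, and small sets $K_n$ for $E'$, such that
$$(B^*\mathbin\triangle O)\cap\Delta\subseteq\bigcup_nK_n.$$

**Lemma 5.3.** *Every Borel subset of $X^2$ is tame.*

*Proof.* First let $K$ be closed. Let $X'\subseteq X\times X^\omega$ be the fiber product of countably many copies of the cover given by $T$. For basic $W\subseteq Q$ and $i\in\omega$, put
$$A_{W,i}=\{(y,a)\in X':(a_i,y)\in|W|\},$$
$$B_{W,i}=\{(x,a)\in X':\forall y'\,[(a_i,y')\in|W|\Rightarrow(y',x)\in K]\}.$$
These sets have the Baire property, so we may shrink $X'$ to make them clopen. Let $O=\bigcup_{W,i}A_{W,i}\times B_{W,i}$. Then $O\cap\Delta\subseteq K^*$.

We claim that $(Q^{-1})^*$ witnesses that $K^*\setminus O$ is small. Suppose not. By Lemma 5.2 and (S2), there are a basic $W\subseteq Q$ and a nonempty $E'$-span $h$ with
$$h\le K^*\setminus O,\qquad\operatorname{src}\bar h\subseteq\operatorname{tgt}W,\qquad W^{-1}W\bar h\le K.$$
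Take a generic point of $h$, with ends $(y,a)$ and $(x,a)$. Then $(y,a)$ is generic in $X'$. By Lemma 5.1(iv), some $a_i$ lies in $|W|^y$, so $(y,a)\in A_{W,i}$.

Both $y$ and $a_i$ are generic in $X$, the latter because $T$ is a span. By (S3), $(a_i,x)\in|W\bar h|$. By (S3) again, $(a_i,y')\in|W|$ implies $(y',x)\in|W^{-1}W\bar h|\subseteq K$. Thus $(x,a)\in B_{W,i}$, and our pair lies in $O$. This contradiction shows that closed sets are tame.

Tame sets are closed under countable unions: pass to the fiber product of the covers, and use Lemma 5.2. They are also closed under complements. If $X'$ and $O$ witness that $B$ is tame, apply the closed case in $(X',E')$ to the complement of $O$. Then compose the two covers and use Lemma 5.2 again. ∎

**Theorem 5.4.** *There is an invariant cover of $(X,E)$ with parameter space $X$ that is contained in $E$.*

*Proof.* Let $X'$, $O$ and $(K_n)$ witness that $E$ is tame, and apply Lemma 5.1 to $(X',E')$. The $F_\sigma$ set $\Delta\cap(O\cup\bigcup_nK_n)$ contains $E'$. By (i) and (ii), the generic pair of the resulting span lies in $(\Delta\cap O)\setminus\bigcup_nK_n$, which is contained in $E'$.

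So $(X',E')$ has an invariant cover contained in $E'$. This is also an invariant cover of $(X,E)$. Over a point $x$, its parameter includes a point $y\mathrel Ex$. Push forward to the pair $(x,y)$ using Lemma 2.1. ∎

## 6. A uniformity on every class

From now on $X=2^\omega$ and $E_1\not\le_BE$. By relativizing, we assume that $E$ is $\Delta^1_1$. Products and inverses now refer to ordinary relations.

Call $V\subseteq X^2$ *ample* if $E$ is a countable union of Borel sets $W$ such that
$$WW^{-1}=\{(y,y'):\exists z\ (y,z),(y',z)\in W\}\subseteq V.$$
Let $\mathcal U$ be the family of symmetric $\Delta^1_1$ relations $V\subseteq E$ for which the sets $W$ can be taken $\Delta^1_1$. This family is countable and closed under finite intersections, and its set of codes is $\Pi^1_1$. It contains $\{(y,y')\in E:y|n=y'|n\}$ for each $n$.

In this section, genericity of points and tuples refers to the Gandy–Harrington topology. This topology is Polish on a dense open set, and coordinate projections are continuous and open. So every nonempty $\Sigma^1_1$ set of tuples contains a tuple all of whose subtuples are generic. We also use the following standard consequence of the first reflection theorem.

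> **Covering principle.** Let $\Phi$ be a hereditary property that is $\Pi^1_1$ on $\Sigma^1_1$, and let $A$ be $\Sigma^1_1$. If every nonempty $\Sigma^1_1$ subset of $A$ has a nonempty $\Sigma^1_1$ subset with $\Phi$, then $A$ is covered by $\Delta^1_1$ sets with $\Phi$.

Apply Theorem 5.4 to the Polish part of the Gandy–Harrington topology, and call the resulting cover $T\subseteq E$. For basic $N\subseteq T$, write $N(x)=\{a:(x,a)\in N\}$. For $x$ in a comeager set, the meager ideal of $T_x$ is a $\sigma$-ideal on $[x]_E$ that depends only on the class. The word *positive* and the symbol $\subseteq^*$ refer to this ideal.

Each nonempty $N(x)$ is positive, and every positive Borel set almost contains a nonempty $N(x)$. The conditions $N(x)\subseteq^*N'(x')$ are Borel.

**Lemma 6.1.** *Let $q\subseteq E$ be a nonempty $\Sigma^1_1$ set, and suppose $N(y)\ne\emptyset$ for generic $(y,z)\in q$. Then there is a nonempty $\Sigma^1_1$ set $q'\subseteq q$ with the following property. If $(y_{i-1},z_i)$ and $(y_i,z_i)$ are generic pairs in $q'$ for $i=1,2,3$, then $N(y_0)\cap N(y_3)$ is positive.*

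*Proof.* For generic $(y,z)\in q$, successively choose basic sets such that
$$N(y)\supseteq^*N_1(z)\supseteq^*N_2(y)\supseteq^*N_3(z)\supseteq^*N_4(y)\supseteq^*N_5(z)\supseteq^*N_6(y)\ne\emptyset.$$
There are countably many possible choices, so one of them works generically on a nonempty $\Sigma^1_1$ set $q'\subseteq q$. Following the chain gives $N_6(y_3)\subseteq^*N(y_0)$. Also $N_6(y_3)\subseteq^*N(y_3)$. ∎

By repeating points, the lemma also applies to shorter chains.

**Proposition 6.2.** *For every $V\in\mathcal U$ there is $U\in\mathcal U$ with $U^3\subseteq V$.*

*Proof.* We first cover $E$ by $\Delta^1_1$ sets $W\subseteq E$ with $(WW^{-1})^3\subseteq V$.

Let $q\subseteq E$ be nonempty and $\Sigma^1_1$. Take sets $W_i$ witnessing $V\in\mathcal U$. Their sections $W_i(y)=\{z:(y,z)\in W_i\}$ cover $[y]_E$. After shrinking $q$, we can therefore fix $i$ and $N$ such that $\emptyset\ne N(y)\subseteq^*W_i(y)$ for generic $(y,z)\in q$.

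Take $q'$ from Lemma 6.1. For a chain of generic pairs in $q'$, the sets $W_i(y_0)$ and $W_i(y_3)$ meet, so $(y_0,y_3)\in V$. The chains with $(y_0,y_3)\notin V$ form a $\Sigma^1_1$ set, which must therefore be empty. The covering principle now gives the desired cover.

Call a symmetric $\Delta^1_1$ relation $U\subseteq E$ *good for $y$* if $U^3\subseteq V$ and every pair $(y,z)\in E$ lies in a $\Delta^1_1$ set $W$ with $WW^{-1}\subseteq U$. This is a $\Pi^1_1$ condition on $y$ and a code for $U$.

Suppose the $\Sigma^1_1$ set of points with no good relation is nonempty. It has a nonempty $\Sigma^1_1$ subset $A$ on which, generically, $\emptyset\ne N(y)\subseteq^*W_0(y)$, for a fixed $N$ and a fixed member $W_0$ of the cover just found. By reflection, choose a symmetric $\Delta^1_1$ relation $U\subseteq E$ with $W_0W_0^{-1}\subseteq U$ and $U^3\subseteq V$. Arguing as above with Lemma 6.1, we can cover $E\cap(A\times X)$ by $\Delta^1_1$ sets $W$ with $WW^{-1}\subseteq U$. So $U$ is good for every point of $A$, a contradiction.

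By $\Delta^1_1$ selection, choose a code $e(y)$ of a good relation $U_{e(y)}$ for each $y$. Then
$$U=\{(y,y'):e(y)=e(y')\text{ and }(y,y')\in U_{e(y)}\}$$
is as required. ∎

Call $(x,\bar y,y)$ *tight* if:

- $\bar y=(y_k)$ is a $\mathcal U$-Cauchy sequence in $[x]_E$, and its limit in $2^\omega$ is $y$;
- for every $\Delta^1_1$ assignment of codes of relations $U_{x,w}\in\mathcal U$ to the pairs of $E$, there is $w\mathrel Ex$ such that $y_k\in U_{x,w}(w)$ for all large $k$.

Tightness is a $\Sigma^1_1$ condition.

**Proposition 6.3.** *If $(x,\bar y,y)$ is tight, then $x\mathrel Ey$.*

*Proof.* Suppose the set $S$ of counterexamples is nonempty. It is $\Sigma^1_1$, because $E$ is $\Delta^1_1$. Write $S$ as a recursive image of a $\Pi^0_1$ subset of $\omega^\omega$, and let $S_\sigma$ be the image of the part extending $\sigma$.

For a $\Sigma^1_1$ set $S'\subseteq S$, let $\partial S'$ be the set of $(x,w)\in E$ such that, for every $U\in\mathcal U$, some $(x,\bar y,y)\in S'$ has $\bar y$ eventually in $U(w)$. This set is $\Sigma^1_1$. It is nonempty when $S'$ is. Otherwise $\Delta^1_1$ selection gives an assignment $U_{x,w}$ that contradicts the tightness of the members of $S'$.

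We construct an increasing sequence $\sigma_j\in\omega^j$ and basic sets $N_j,M_j\subseteq T$ such that
$$\{(x,w)\in\partial S_{\sigma_j}:N_j(w)\cap M_j(x)\text{ is positive}\}\text{ is nonmeager}.\tag{4}$$
We also require $\overline{N_{j+1}}\subseteq N_j$ and $\overline{M_{j+1}}\subseteq M_j$, with diameters tending to $0$ in a complete metric on $T$. Start with $N_0=M_0=T$.

Suppose (4) holds at $j$. We can choose $N=N_{j+1}$ and $M=M_{j+1}$, as small as required, and a nonempty $\Sigma^1_1$ set $P\subseteq\partial S_{\sigma_j}$, such that
$$\emptyset\ne N(w)\subseteq^*M(x)\quad\text{for generic }(x,w)\in P.$$
Put $B=\bigcup_l\partial S_{\sigma_j{}^\frown l}$, which is $\Sigma^1_1$. If no choice of $l$ preserves (4), then $N(w')\cap M(x)$ is not positive for generic $(x,w')\in B$. Assume this, and consider the $\Pi^1_1$ relation
$$V=\{(w,w'):\text{there is no }x\text{ with }(x,w)\in P\text{ and }(x,w')\in B\}.$$

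We claim that every nonempty $\Sigma^1_1$ set $q\subseteq E$ has a nonempty $\Sigma^1_1$ subset $q'$ with $q'(q')^{-1}\subseteq V$. This is trivial if the first projection of $q$ misses the second projection of $P$. Otherwise shrink $q$ so that the former projection is contained in the latter. Then $N(w)\ne\emptyset$ for generic $(w,z)\in q$, and we take $q'$ from Lemma 6.1. If $q'(q')^{-1}\not\subseteq V$, take a generic tuple $(x,w,z,w')$ witnessing this. Then $N(w)\cap N(w')$ is positive and $N(w)\subseteq^*M(x)$, contrary to our assumption about $B$. This proves the claim.

By the covering principle, selection and separation, $V$ contains a member of $\mathcal U$. By Proposition 6.2, choose $U\in\mathcal U$ with $U^2\subseteq V$. Since $P\subseteq\partial S_{\sigma_j}$, for some $l$ the set
$$S'=\{(x,\bar y,y)\in S_{\sigma_j{}^\frown l}:\exists w\ [(x,w)\in P\text{ and }\bar y\text{ is eventually in }U(w)]\}$$
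is nonempty. Take $(x,w')\in\partial S'\subseteq B$. Some sequence is then eventually in both $U(w')$ and $U(w)$, where $(x,w)\in P$. So $(w,w')\in U^2\subseteq V$, contradicting the definition of $V$. Thus the construction continues.

The $\sigma_j$ determine a point $(x,\bar y,y)\in S$. By (4), choose $(x_j,w_j)\in\partial S_{\sigma_j}$ and $a_j\in N_j(w_j)\cap M_j(x_j)$. Then $x_j\to x$ and $w_j\to y$ in $2^\omega$. The sequences $(x_j,a_j)$ and $(w_j,a_j)$ converge in $T$, necessarily to $(x,a)$ and $(y,a)$ for a common point $a$. Since $T\subseteq E$, we get $x\mathrel Ey$, a contradiction. ∎

## 7. Proof of Theorem 1

For a countable set $J$, call two points of $X\times J$ equivalent if their first coordinates are. This relation is Borel bireducible with $E$, so the relativizations of Proposition 6.2 apply to it. In the definition of ampleness, the middle point $z$ may be taken from $X$.

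An *ample pseudometric* is a Borel pseudometric $d\le1$ that equals $1$ on inequivalent pairs and for which every relation $\{d<\varepsilon\}$ is ample.

**Lemma 7.1.** *Let $d^+$ be a pseudometric with analytic strict sublevel sets, and let $g\le d^+$ be a Borel function. There is a Borel pseudometric $d$ with $g\le d\le d^+$.*

*Proof.* Call a set of edges with positive rational lengths *safe* if every path from $p$ to $p'$ has length at least $g(p,p')$, where edges may be used in either direction. Safety is $\boldsymbol\Pi^1_1$ on $\boldsymbol\Sigma^1_1$. It is preserved by increasing unions, and by adding an edge for each path.

Start with the edges $(p,p',\ell)$ such that $d^+(p,p')<\ell$. Alternately enlarge to a safe Borel set, by reflection, and add an edge for each path. The union is Borel, safe and closed under paths. Let $d(p,p')$ be the infimum of the lengths of its edges from $p$ to $p'$. ∎

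**Lemma 7.2.** *For every coanalytic ample relation $V$ there is an ample pseudometric equal to $1$ off $V$.*

*Proof.* By separation, $V$ contains a Borel ample relation. The relativized Proposition 6.2 gives symmetric Borel ample relations $U_n\subseteq V$, consisting of equivalent pairs, with $U_{n+1}^3\subseteq U_n$. The usual metrization lemma defines a pseudometric for this uniformity as an infimum over finite chains, so its strict sublevel sets are analytic. Rescale and truncate it so that it equals $1$ off $U_0$. Then apply Lemma 7.1, with $g$ the indicator function of the complement of $U_0$. ∎

Enumerate $\mathcal U$, take pseudometrics $\delta_n$ for its members from Lemma 7.2, and put $d=\sum_n2^{-n-1}\delta_n$. This is an ample metric on $X$. For a class $C$, let $\widehat C$ be its $d$-completion. The inclusion of $C$ in $X$ extends to a continuous map $\lambda_C:\widehat C\to X$. We claim that
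$$\lambda_C^{-1}(C)\text{ is comeager in }\widehat C.\tag{5}$$

Fix $x\in C$. For each of the countably many assignments in the definition of tightness, choose radii $\varepsilon_w>0$ with $\{d<\varepsilon_w\}\subseteq U_{x,w}$. The union of the balls $B(w,\varepsilon_w)$, for $w\in C$, is dense and open in $\widehat C$. A point lying in all these unions is the limit of a sequence that gives a tight triple. So (5) follows from Proposition 6.3.

There need not be a Borel choice of dense sequences in the classes. We therefore add artificial points.

**Lemma 7.3.** *For some countable set $J$, the metric $d$ extends from $X=X\times\{0\}$ to a Borel pseudometric on $X\times J$ in which $\{x\}\times J$ is dense in $[x]_E\times J$ for every $x$.*

*Proof.* Let $d$ be any ample pseudometric on $Y=X\times J_0$, and put $A=X\times\omega^2$. We extend $d$ to an ample pseudometric on $Y\sqcup A$ such that $[x]_E\times J_0$ lies in the closure of $\{x\}\times\omega^2$ for every $x$. Iterating this $\omega$ times proves the lemma.

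By ampleness there are sets $Z(x,n,i)$, uniformly Borel in $x$ and of diameter at most $2^{-n}$, with $\bigcup_iZ(x,n,i)=[x]_E\times J_0$. Let $V$ consist of the equivalent pairs $a,a'\in A$ that have the same index $n$ and satisfy
$$d(p,p')\le3\cdot2^{-n}\quad\text{for all }p\in Z(a),\ p'\in Z(a').$$

This relation is coanalytic. To see that it is ample, fix $n$ and $i$. The analytic set
$$W=\{(a,z):a\text{ has index }n\text{ and }Z(a)\cap Z(z,n,i)\ne\emptyset\}$$
satisfies $WW^{-1}\subseteq V$. By reflection it lies in a Borel set with the same property. The equivalent pairs $(a,z)$ not covered by these Borel sets have $Z(a)=\emptyset$. For each $n$ they form one more such set.

Take an ample pseudometric $\delta$ on $A$ equal to $1$ off $V$. Use $d$ on $Y$ and $\delta$ on $A$, and join each $a$ of index $n$ to each $p\in Z(a)$ by an edge of length $2\cdot2^{-n}$. Let $d^+$ be the resulting path pseudometric, truncated at $1$.

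Consider an excursion through $A$ from $p$ to $p'$, entering at $a$ and leaving at $a'$. If $(a,a')\notin V$, its length is at least $1$. Otherwise its length is at least $4\cdot2^{-n}\ge d(p,p')$. So $d^+$ extends $d$. It also equals $1$ on inequivalent pairs. Lemma 7.1 gives a Borel pseudometric below $d^+$ that retains these two properties, and this pseudometric is as required. ∎

Let $M_C\supseteq\widehat C$ be the metric completion of $C\times J$. Katětov's construction embeds any Polish metric space $M$ canonically in a space $K(M)$ isometric to the Urysohn space $\mathbb U$. From a dense sequence in $M$ it produces, in a Borel way, a dense sequence in $K(M)$ and an isometry of $K(M)$ onto $\mathbb U$; see [GK, Chapter 2] and [EFPRTT, §2].

Using the dense sequences $\{x\}\times J$, we obtain isometries $\theta_x:K(M_{[x]})\to\mathbb U$. The maps $(x,w)\mapsto\theta_x(w)$ and
$$\alpha(x,y)=\theta_x\theta_y^{-1}\in G:=\operatorname{Iso}(\mathbb U)$$
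are Borel on $E$. Define a Borel equivalence relation on $X\times G$ by
$$(x,g)\approx(y,h)\iff x\mathrel Ey\text{ and }h=g\,\alpha(x,y).$$

**Lemma 7.4.** *The relation $\approx$ is smooth.*

*Proof.* For clopen $A\subseteq X$ and basic open $O\subseteq\mathbb U$, the set
$$\{(x,g):\exists w\in A\cap[x]_E\ \ g\theta_x(w)\in O\}$$
is analytic and $\approx$-invariant. Suppose $(x,g)$ and $(y,h)$ lie in the same sets of this form, and put $C=[x]_E$ and $D=[y]_E$. Then $(h\theta_y)^{-1}g\theta_x$ maps the closure of $A\cap C$ onto the closure of $A\cap D$, for every clopen $A$. So it maps $\widehat C$ isometrically onto $\widehat D$ and carries $\lambda_C$ to $\lambda_D$. By (5), $C=D$.

If $\approx$ were not smooth, the theorem of Harrington, Kechris and Louveau [HKL] would give a Borel reduction $f$ of $E_0$ to $\approx$. Each of the sets above has a meager or comeager preimage under $f$. So $f$ maps a comeager set into $C\times G$ for a single class $C$. On $C\times G$ the relation $\approx$ is smooth, via $(x,g)\mapsto g\alpha(x,x_0)$ for a fixed $x_0\in C$. But $E_0$ is not smooth on any comeager set. ∎

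Choose $\approx$-invariant Borel sets $B_j\subseteq X\times G$ that separate the $\approx$-classes. Let $F_j(x)$ be the regular closed subset of $G$ that differs from the section $(B_j)_x$ by a meager set. Then $\Phi(x)=(F_j(x))_j$ is a Borel map into the Effros Borel space $F(G)^\omega$, on which $G$ acts by right translation.

If $x\mathrel Ey$, then $\Phi(y)=\Phi(x)\alpha(x,y)$. Conversely, suppose $\Phi(y)=\Phi(x)k$. Then $(x,g)\approx(y,gk)$ for generic $g$, so $x\mathrel Ey$ and $k=\alpha(x,y)$. Thus $\Phi$ reduces $E$ to the orbit equivalence relation, and each $\Phi(x)$ has trivial stabilizer.

The saturation of $\Phi(X)$ is analytic, and the set of points with trivial stabilizer is coanalytic. Invariant separation gives an invariant Borel set between them, and $G$ acts freely on it. This proves Theorem 1. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* Suppose $E$ is treeable and not essentially countable, and that $E_1\not\le_BE$. The main dichotomy of [CLM] gives a continuous map $\varphi:(2^\omega)^\omega\to X$ with the following property: if $n$ is the last column in which $\alpha$ and $\beta$ differ, then $\varphi(\alpha)$ and $\varphi(\beta)$ are at finite distance greater than $n$ in the treeing.

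Apply Lemma 2.1 to $\varphi$, and apply Theorem 5.4 to $E$ on the resulting space. Use the notation $N(x)$ of Section 6 for this cover. There are $k$, $N$ and a nonmeager Borel set of $\alpha$ for which $N(\varphi(\alpha))$ is nonempty and almost contained in the ball of radius $k$ about $\varphi(\alpha)$.

By Kuratowski–Ulam, this set contains uncountably many generic points that differ only in column $2k$. The ideal on their common class is ccc, so two of the sets $N(\varphi(\alpha))$ have positive intersection. The corresponding points are at distance at most $2k$, a contradiction. ∎

*Proof of Corollary 3.* An idealistic Borel relation $E$ does not reduce $E_1$ [KL, Theorem 4.1]. Free Borel actions have Borel orbit equivalence relations, so Theorem 1 reduces $E$ to a Borel orbit equivalence relation. By [CM, Proposition 1.5], which rests on a lemma of Kechris and Macdonald, an idealistic relation with such a reduction is classwise Borel isomorphic to a Borel orbit equivalence relation. ∎
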